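\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\hn}{\mathbb H^n}
\newcommand{\hh}{\mathbb H}
\newcommand{\rr}{\mathbb R}
\newcommand{\WW}{\mathbb W}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The Bernstein problem for intrinsic Lipschitz graphs]{The Bernstein problem for intrinsic Lipschitz graphs in higher dimensional Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C17, 53A10, 35R03, 35D40}
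\keywords{Minimal surfaces; Bernstein problem; Heisenberg group; intrinsic Lipschitz graphs}

\begin{document}

\begin{abstract}
In the sub-Riemannian Heisenberg group $\hn$, $n\geq2$, we prove that minimal intrinsic Lipschitz graphs of slope at most $c\sqrt{n/\log n}$ are smooth, and that the entire ones are vertical hyperplanes. Hence the theorems of De Giorgi--Nash and of Moser hold for graphs of any prescribed slope, provided that the dimension is large. Neither stability nor Euclidean regularity is assumed.
\end{abstract}
\maketitle

\section{Introduction}

The Euclidean Bernstein theorem fails for minimal graphs over $\rr^n$ when $n\geq 8$ \cite{BDG}. What survives in every dimension is Moser's theorem \cite{Moser}: an entire minimal graph of bounded slope is a hyperplane. Its local counterpart, a consequence of the De Giorgi--Nash theorem, is that Lipschitz minimal graphs are smooth.

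\medskip
In the Heisenberg group $\hn$, the flat objects are the \emph{vertical hyperplanes}, and the role of Lipschitz graphs is played by the \emph{intrinsic Lipschitz graphs} of Franchi, Serapioni and Serra Cassano \cite{FSS11}. These are the graphs by which boundaries of perimeter minimizers are approximated \cite{Monti,MS}. The slope of the intrinsic graph of a function $\varphi$ is measured by a nonlinear \emph{intrinsic gradient} $\nabla^\varphi\varphi$. It is therefore natural to ask whether a bound on $\nabla^\varphi\varphi$ forces a minimal graph to be smooth and, if it is entire, to be flat.

\medskip
The Euclidean proofs break down for two reasons. First, an intrinsic Lipschitz function is only $\frac12$-H\"older continuous in the vertical variable $t$, whereas the weak form of the minimal surface equation contains $\partial_t\varphi$. Second, even for smooth solutions, differentiating the equation horizontally produces commutator terms which involve the derivatives of $\partial_t\varphi$. These terms are scale invariant, and they are not small unless the slope is.

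\medskip
In $\hh^1$ the answer is negative. Rigidity does hold for complete, stable, non-characteristic surfaces of class $C^2$ \cite{DGNP,HRR}, and for entire stable intrinsic graphs which are locally Lipschitz in the Euclidean sense \cite{BSV,NS}. However, Monti, Serra Cassano and Vittone \cite{MSV} showed that the graph of $\varphi=\sgn(t)\sqrt{L|t|}$, whose slope is $L$, bounds a global perimeter minimizer.

\medskip
In higher dimension, non-flat entire minimal intrinsic graphs were found in \cite{BSV} for $n\geq5$, while rigidity in $\hh^2$ was proved in \cite{GPV} under stability and structural assumptions on the curvature. Recently, Giovannardi and Verzellesi \cite{GV} constructed, for every $n\geq2$, a smooth entire intrinsic graph which bounds a global perimeter minimizer and is not flat. Its slope is unbounded. As for regularity, Capogna, Citti and Manfredini \cite{CCM} proved smoothness for limits of Riemannian minimal graphs with uniformly bounded \emph{Euclidean} gradient. In particular, their theorem takes a bound on $\partial_t\varphi$ as a hypothesis.

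\medskip
We show that a bound on the intrinsic slope restores both rigidity and regularity, and that the admissible bound tends to infinity with the dimension. Minimality is understood in the viscosity sense (Definition \ref{def_min}). This includes boundaries of perimeter minimizers, as well as all $C^2$ graphs with vanishing horizontal mean curvature, stable or not. Throughout the paper,
\begin{equation}\label{eq_Ln}
L_n:=c\,\sqrt{\frac{n}{\log n}},
\end{equation}
where $c>0$ is an absolute constant, fixed in Section \ref{sec_phi}. We make no attempt to optimize it.

\begin{theorem}\label{thm_bernstein}
Let $n\geq2$. Let $S\subseteq\hn$ be the entire intrinsic graph of an intrinsic Lipschitz function $\varphi$ with $\|\nabla^\varphi\varphi\|_\infty\leq L_n$. If $S$ is minimal, then $S$ is a vertical hyperplane.
\end{theorem}

\begin{theorem}\label{thm_regularity}
Let $n\geq 2$, and let $U\subseteq\WW:=\{x_1=0\}$ be open. Let $\varphi:U\to\rr$ be locally intrinsic Lipschitz, with $\|\nabla^\varphi\varphi\|_\infty\leq L_n$. If its intrinsic graph is minimal, then $\varphi\in C^\infty(U)$. Moreover,
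\begin{equation}\label{eq_dt}
|\partial_t\varphi(w)|\leq\frac{C(n)}{R}
\end{equation}
whenever the ball of radius $R$ centered at $w\cdot\exp(\varphi(w)X_1)$ is contained in $U\cdot\exp(\rr X_1)$.
\end{theorem}

Thus, given any $L\geq2$, both conclusions hold for all graphs of slope at most $L$ as soon as $n\geq CL^2\log L$. The proofs do not use the graph structure, and they give the following statement on the horizontal Gauss map.

\begin{corollary}\label{cor_gauss}
Let $n\geq2$, and let $E$ be a perimeter minimizer in an open set $\Om\subseteq\hn$. Assume that its horizontal normal lies, almost everywhere, in a spherical cap of radius
\[
\arctan L_n=\frac\pi2-O\left(\sqrt{\frac{\log n}{n}}\right).
\]
Then $\partial E$ is smooth and non-characteristic. If $\Om=\hn$ and $\partial E\neq\emptyset$, then $E$ is a vertical half-space.
\end{corollary}

The radius of the cap is asymptotically optimal, because the normal of the example in \cite{GV} takes values in an open hemisphere. The assumption $n\geq2$ is necessary by \cite{MSV}. We do not know whether, for a fixed $n\geq 2$, the two theorems hold for every finite slope.

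\medskip
The main point is the estimate \eqref{eq_dt}. Its proof compares the hypersurface with itself at two points, and never differentiates the equation. The whole argument consists of four steps.
\begin{enumerate}
\item If the estimate fails, a suitable function of $p^{-1}\cdot q$ has a positive maximum at a pair of points $p,q\in S$. By minimality, its second derivatives along any two orthonormal frames of the horizontal tangent spaces at $p$ and $q$ have non-positive sum.
\item We rotate one frame with respect to the other by means of the complex structure. Owing to non-commutativity, each of the $2n-2$ complex tangent directions gives a positive contribution. The difference between the two tangent spaces gives a negative contribution, which grows with the slope but involves only one direction. The balance between the two effects is \eqref{eq_Ln}.
\item Once $S$ is known to be Lipschitz in the Euclidean sense, we approximate it by solutions to Riemannian double obstacle problems. These inherit the Lipschitz bound from the obstacles, and they eventually detach from them. Smoothness then follows from \cite{CCM}.
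\item For an entire graph, we let $R\to\infty$ and apply Moser's theorem.
\end{enumerate}
The doubling of variables goes back to Ishii and Lions \cite{IL,CIL}. The rotation in the second step is an analogue of the couplings used by Kendall \cite{Kendall} to control L\'evy areas. Its infinitesimal counterpart is the vertical term in the curvature-dimension inequality of Baudoin and Garofalo \cite{BG}.

\section{Preliminaries}

\subsection{Heisenberg groups}
We use the normalization of \cite{GV}. Points of $\hn$ are written as $p=(z,t)$, with $z=(x,y)\in\rr^{2n}$. Setting $J(x,y)=(-y,x)$, the group law is
\[
(z,t)\cdot(z',t')=\big(z+z',\,t+t'-\langle Jz,z'\rangle\big).
\]
We identify $v\in\rr^{2n}$ with the point $(v,0)$, and we associate with it the left-invariant horizontal vector field $Z_v=\partial_v-\langle Jz,v\rangle\partial_t$. Its flow is $s\mapsto p\cdot sv$. It preserves the Lebesgue measure, and its orbits are Euclidean straight lines. We set $X_i=Z_{e_i}$, $Y_i=Z_{Je_i}$ and $T=\partial_t$. The horizontal gradient $\nabla\phi\in\rr^{2n}$ is defined by $\langle\nabla\phi,v\rangle=Z_v\phi$. Euclidean derivatives are denoted by $D$, and Euclidean norms by $|\cdot|$. We split vectors of $\rr^{2n}$ as
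\[
z=x_1e_1+z_\perp,\qquad\langle z_\perp,e_1\rangle=0.
\]
The gauge $\|(z,t)\|=(|z|^4+4t^2)^{1/4}$ is homogeneous under the dilations $(z,t)\mapsto(\lambda z,\lambda^2t)$, and $\|p^{-1}\cdot q\|$ is a distance. Its open balls are denoted by $B(p,R)$, and $B_R=B(0,R)$. Finally, if $p^{-1}\cdot q=(z,t)$ and $v,v'\in\rr^{2n}$, then
\begin{equation}\label{eq_move}
(p\cdot sv)^{-1}\cdot(q\cdot sv')=\Big(z+s(v'-v),\ t-s\langle Jz,v+v'\rangle+s^2\langle Jv,v'\rangle\Big).
\end{equation}

\subsection{Perimeter and minimal boundaries}
Let $\Om\subseteq\hn$ be open. The horizontal perimeter $P(E,\Om)$ is the total variation in $\Om$ of $\nabla\chi_E$. When it is locally finite, $\nabla\chi_E=\nu_E\,P(E,\cdot)$, where $\nu_E$ is the inner horizontal unit normal. Such a set is a \emph{perimeter minimizer} in $\Om$ if $P(E,O)\leq P(F,O)$ whenever $O$ is open and $E\Delta F\Subset O\Subset\Om$.

From now on, $E\subseteq\Om$ is an open set which coincides with the interior of its closure, and $\overline E$ and $\partial E$ are relative to $\Om$. By the density estimates (cf. \cite{MV15}), every perimeter minimizer has a representative of this kind with $|\partial E|=0$, and we always choose it.

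If $\phi$ is of class $C^2$ and $\nabla\phi(p)\neq0$, we set
\begin{equation}\label{eq_M}
\M\phi(p):=|\nabla\phi|\,\divv\left(\frac{\nabla\phi}{|\nabla\phi|}\right)(p)=\sum_{i=1}^{2n-1}D^2\phi(p)\big[Z_{v_i}(p),Z_{v_i}(p)\big].
\end{equation}
Here $v_1,\ldots,v_{2n-1}$ is any orthonormal basis of the orthogonal complement of $\nabla\phi(p)$.

\begin{definition}\label{def_min}
We say that $\partial E$ is \emph{minimal} in $\Om$ if the following holds for both $F=\overline E$ and $F=\Om\setminus E$. Whenever $\phi$ is of class $C^2$, $\phi|_F$ has a local maximum at $p\in F$ and $\nabla\phi(p)\neq0$, then $\M\phi(p)\leq0$.
\end{definition}

This notion is invariant under left translations, dilations and unitary transformations of $z$. By \eqref{eq_M} and the second-order condition for constrained maxima, a non-characteristic boundary of class $C^2$ is minimal if and only if its horizontal mean curvature vanishes. The next fact is proved as in the Euclidean case \cite{CC}.

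\begin{proposition}\label{prop_minimizer}
If $E$ is a perimeter minimizer in $\Om$, then $\partial E$ is minimal in $\Om$.
\end{proposition}
\begin{proof}
Both choices of $F$ are perimeter minimizers. Let $\phi$ and $p$ be as in Definition \ref{def_min}, and assume by contradiction that $\M\phi(p)>0$. Subtracting $\phi(p)+|\cdot-p|^4$, we may assume that $\phi(p)=0$ and that the maximum is strict. Let $B$ be a small ball around $p$, on which $\mathbf X=\nabla\phi/|\nabla\phi|$ has positive divergence. Let $\gamma:\rr\to[0,1]$ be smooth, non-decreasing, and zero exactly on $(-\infty,-\eta]$. If $\eta>0$ is small, there is $h\in C^2_c(B;[0,1])$ which agrees with $\gamma(\phi)$ near $F\cap B$.

By the coarea formula \cite{FSS96} and minimality, $P(F,B)$ does not exceed the total variation of $\nabla((1-h)\chi_F)$ in $B$. Hence
\[
\int_F\divv(h\mathbf X)\leq\int h\,dP(F,\cdot)\leq\int_F|\nabla h|=\int_F\langle\nabla h,\mathbf X\rangle,
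\]
that is, $\int_Fh\divv\mathbf X\leq0$. This is impossible, since $F$ has positive measure in every neighborhood of $p$.
\end{proof}

\subsection{Intrinsic graphs and slope}\label{sec_slope}
Let $U\subseteq\WW$ be open, and let $\varphi\in C(U)$. The \emph{intrinsic graph} of $\varphi$ is the boundary, in $\Om=U\cdot\rr e_1$, of
\[
E_\varphi=\{w\cdot se_1\,:\,w\in U,\ s>\varphi(w)\}.
\]
For $L>0$, set $\C_L:=\{v\in\rr^{2n}\,:\,v_1\geq L|v_\perp|\}$. We say that $E$ has \emph{slope at most $L$} in $\Om$ if $Z_v\chi_E\geq0$, in the sense of distributions, for every $v\in\C_L$. For sets of locally finite perimeter, this means that $\nu_E$ lies almost everywhere in the dual cone
\[
\C_L^*=\{\xi\in\rr^{2n}\,:\,|\xi_\perp|\leq L\xi_1\}.
\]
We need only the following property of locally intrinsic Lipschitz functions \cite{FSS11,CMPS}: they are continuous, $E_\varphi$ has locally finite perimeter, and
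\[
\nu_{E_\varphi}=\frac{(1,-\nabla^\varphi\varphi)}{\sqrt{1+|\nabla^\varphi\varphi|^2}},\qquad\nabla^\varphi=(X_2,\ldots,X_n,\ \partial_{y_1}-2\varphi\,\partial_t,\ Y_2,\ldots,Y_n).
\]
In particular, $E_\varphi$ has slope at most $L$ if $\|\nabla^\varphi\varphi\|_\infty\leq L$. The following is an explicit form of the cone property of \cite{MV12}.

\begin{proposition}\label{prop_cone}
Let $E$ have slope at most $L$ in $\Om$, and set $\Lambda=2+L^{-1/2}$.
\begin{enumerate}
\item Let $v\in\C_L$, and assume that $p\cdot sv\in\Om$ for $s\in[0,1]$. If $p\in E$, then $p\cdot v\in E$. If $p\in\overline E$, then $p\cdot v\in\overline E$.
\item Let $p\in\overline E$, $q\in\Om\setminus E$ and $(z,t)=p^{-1}\cdot q$. If the closed ball of center $p$ and radius $\Lambda\|(z,t)\|$ is contained in $\Om$, then
\begin{equation}\label{eq_cone}
x_1\leq L|z_\perp|+\sqrt{2L|t|}.
\end{equation}
\end{enumerate}
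\end{proposition}
\begin{proof}
Since the flow of $Z_v$ preserves the measure, $\chi_E(p'\cdot v)\geq\chi_E(p')$ for almost every $p'$ near $p$. If $p\in E$, a neighborhood of $p\cdot v$ is then contained in $\overline E$, whence $p\cdot v\in E$. The case $p\in\overline E$ follows by approximation.

Next, assume that \eqref{eq_cone} fails. Moving $p$ slightly, we may assume that $p\in E$. Set $a=x_1-L|z_\perp|>\sqrt{2L|t|}$. The vectors
\[
v=\frac{z-ae_1}{2},\qquad v_\pm=\frac a2e_1\pm\frac taJe_1
\]
belong to $\C_L$. Moreover, $v_+\cdot v_-=(ae_1,t)$ and $v\cdot v_+\cdot v_-\cdot v=(z,t)$. The lengths of the four factors add up to at most $2|z|+\sqrt{2|t|/L}\leq\Lambda\|(z,t)\|$. Four applications of (1) give $q\in E$, a contradiction.
\end{proof}

\subsection{Riemannian approximation}
For $\eps>0$, let $g_\eps$ be the Riemannian metric for which $X_1,\ldots,Y_n,\eps T$ is an orthonormal frame. We use the main result of \cite{CCM}.

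\begin{theorem}[Capogna--Citti--Manfredini]\label{thm_ccm}
Let $n\geq2$, let $U\subseteq\WW$ be open, and let $\eps_j\to0^+$. Let $\varphi_j\in C^\infty(U)$ be functions whose intrinsic graphs have zero mean curvature with respect to $g_{\eps_j}$. If $(\varphi_j)_j$ is bounded in the Euclidean Lipschitz norm and converges uniformly to $\varphi$, then $\varphi\in C^\infty(U)$.
\end{theorem}

\section{Proof of the main results}
In the rest of the paper, $n\geq2$.

\subsection{A two-point inequality}
In the proof of the vertical estimate, minimality is used only through the following fact.

\begin{proposition}\label{prop_two}
Let $\partial E$ be minimal in $\Om$. Let $\Gamma$ be of class $C^2$ near $(p,q)$, and assume that its restriction to $\overline E\times(\Om\setminus E)$ has a local maximum at $(p,q)$. Assume that the horizontal gradients $\nabla_p\Gamma$ and $\nabla_q\Gamma$ do not vanish there, and let $(v_i)$ and $(v_i')$ be orthonormal bases of their respective orthogonal complements. Then
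\begin{equation}\label{eq_two}
\sum_{i=1}^{2n-1}\frac{d^2}{ds^2}\bigg|_{s=0}\Gamma(p\cdot sv_i,\,q\cdot sv_i')\leq0.
\end{equation}
\end{proposition}
\begin{proof}
Let $F$ be either $\overline E$ or $\Om\setminus E$. Let $(\xi,X)$ belong to the superjet, relative to $F$, of the zero function at $\bar p\in F$. This means that
\[
\langle\xi,h\rangle+\tfrac12X[h,h]\geq o(|h|^2)\qquad\text{as }h\to0,\ \bar p+h\in F.
\]
For every $\tau>0$, the function $-\langle\xi,h\rangle-\frac12X[h,h]-\tau|h|^2$ has a local maximum on $F$ at $h=0$. If its horizontal gradient at $\bar p$ is not zero, Definition \ref{def_min} and \eqref{eq_M} give, as $\tau\to0$,
\begin{equation}\label{eq_jet}
\sum_iX\big[Z_{\bar v_i}(\bar p),Z_{\bar v_i}(\bar p)\big]\geq0,
\end{equation}
where $(\bar v_i)$ is an orthonormal basis of the orthogonal complement of that gradient. By continuity, \eqref{eq_jet} extends to the elements of the closed superjets whose horizontal gradient is not zero.

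We apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on the locally compact sets $\overline E$ and $\Om\setminus E$, with test function $-\Gamma$. For every $\eta>0$, it provides matrices $X,X'$ such that $(-D_p\Gamma,X)$ and $(-D_q\Gamma,X')$ belong to the closed superjets at $p$ and $q$, and
\[
\begin{pmatrix}X&0\\0&X'\end{pmatrix}\leq-D^2\Gamma+\eta\,(D^2\Gamma)^2.
\]
Evaluate this inequality on $(Z_{v_i}(p),Z_{v'_i}(q))$, sum over $i$, use \eqref{eq_jet} and let $\eta\to0$. Since $s\mapsto(p\cdot sv_i,q\cdot sv_i')$ is affine, we obtain \eqref{eq_two}.
\end{proof}

We will use \eqref{eq_two} with the following frames.

\begin{proposition}\label{prop_frames}
Let $\nu,\nu'\in\rr^{2n}$ be unit vectors, with $\delta:=|\nu-\nu'|<2$. Let $\theta\in[0,1]$ and $\sigma\in\{-1,1\}$. There are orthonormal bases $(v_i)$ and $(v_i')$ of the orthogonal complements of $\nu$ and $\nu'$ such that
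\begin{align}
-\sigma\sum_i\langle Jv_i,v_i'\rangle&\geq\tfrac32(n-1)\theta-\delta,\label{eq_f1}\\
\sum_i|v_i'-v_i|^2&\leq4(n-1)\theta^2+2\delta^2,\label{eq_f2}\\
\sum_i\langle v_i'-v_i,b\rangle^2&\leq2(\theta^2+\delta^2)|b|^2\qquad\text{for every }b\in\rr^{2n}.\label{eq_f3}
\end{align}
\end{proposition}
\begin{proof}
Let $Q$ be the orthogonal map which fixes $\nu$ and $J\nu$, and which equals $\cos\theta\,I-\sigma\sin\theta\,J$ on their orthogonal complement. Let $Q'$ be the rotation which maps $\nu$ to $\nu'$ and fixes the vectors orthogonal to both. Choose any orthonormal basis $(v_i)$ of the orthogonal complement of $\nu$, and set $v_i'=Q'Qv_i$.

There is a unit vector $f$, orthogonal to $\nu$, such that $|Q'f-f|=\delta$ and $Q'v-v=\langle v,f\rangle(Q'f-f)$ for every $v$ orthogonal to $\nu$. Hence
\begin{equation}\label{eq_split}
v_i'-v_i=(Qv_i-v_i)+\langle Qv_i,f\rangle\,(Q'f-f).
\end{equation}
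It follows that
\[
\sum_i\langle Jv_i,v_i'\rangle=-\sigma(2n-2)\sin\theta+\langle JQ^{-1}f,Q'f-f\rangle.
\]
Since $\sin\theta\geq\frac34\theta$, this gives \eqref{eq_f1}. As a linear function of $v_i$, the first term on the right of \eqref{eq_split} has rank at most $2n-2$ and norm at most $\theta$. The second has rank at most one and norm $\delta$. This gives \eqref{eq_f2} and \eqref{eq_f3}.
\end{proof}

\subsection{The comparison function}\label{sec_phi}
For an absolute constant $c_1\in(0,1)$, set
\[
\kappa:=c_1\sqrt{\frac n{\log n}},\qquad k:=2+\max\{\log\kappa,0\},\qquad L:=L_n:=\frac{c_1}{4}\,\kappa.
\]
Thus $c=c_1^2/4$ in \eqref{eq_Ln}. Since $\kappa\geq c_1$ and $k\leq4\log n$, we can fix $c_1$ so small that, for every $n\geq2$,
\begin{equation}\label{eq_param}
L\leq\tfrac14\min\{\kappa,\kappa^2\},\qquad k\kappa^2\leq10^{-6}(n-1).
\end{equation}
In particular, $\kappa\leq10^{-3}(n-1)$. Distinguishing the cases $\kappa\leq1$ and $\kappa>1$, we also get $k\leq n$. Define
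\[
\Phi(z):=\big(x_1^k-\kappa^k|z_\perp|^k\big)^{1/k},\qquad z\in\C_\kappa.
\]
This function is continuous, homogeneous of degree one, and zero on $\partial\C_\kappa$. Since $k\geq 2$, it is of class $C^2$ in the interior of $\C_\kappa$. Moreover,
\begin{equation}\label{eq_phibounds}
x_1-\kappa|z_\perp|\leq\Phi(z)\leq x_1.
\end{equation}
At an interior point $z$, write $z_\perp=|z_\perp|\hat z$, where $\hat z$ is a unit vector orthogonal to $e_1$, and set
\[
r:=\frac{\kappa|z_\perp|}{x_1}\in[0,1),\qquad a:=(1-r^k)^{\frac1k-1}\geq1,\qquad\ell:=\kappa r^{k-1},\qquad m:=\frac{a\kappa^2r^{k-2}}{x_1},
\]
with the convention $0^0=1$. Then
\begin{equation}\label{eq_dphi}
D\Phi(z)=a\,(e_1-\ell\hat z).
\end{equation}

\begin{proposition}\label{prop_phi}
Assume that $\ell\leq2L$ at $z$. Then
\begin{equation}\label{eq_phi1}
|z|\leq\sqrt2\,x_1,\qquad\Phi(z)\geq\frac{x_1}2,\qquad mx_1\leq2\kappa^2,\qquad mx_1\leq3\kappa\,|D\Phi(z)|.
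\end{equation}
Moreover, there is $b\in\rr^{2n}$, with $|b|^2\leq2$, such that
\begin{equation}\label{eq_phi2}
-D^2\Phi(z)[h,h]\leq m\big(|h|^2+2(k-1)\langle h,b\rangle^2\big)\qquad\text{for every }h\in\rr^{2n}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq_param}, $r^k\leq r^{k-1}\leq\frac12$, whence $a\leq2$. This gives the second and third inequalities in \eqref{eq_phi1}. The first amounts to $r\leq\kappa$. This is clear if $\kappa\geq1$. Otherwise $k=2$, and $r=\ell/\kappa\leq\kappa$ by \eqref{eq_param}. For the last one, the choice of $k$ ensures that $\kappa^{1/(k-1)}\leq3$, so that
\[
mx_1=a\,\kappa^{1+\frac1{k-1}}\,\ell^{\frac{k-2}{k-1}}\leq3\kappa\,a\sqrt{1+\ell^2}=3\kappa\,|D\Phi(z)|.
\]
Next, write $\Phi=x_1f(|z_\perp|/x_1)$, where $f(s)=(1-\kappa^ks^k)^{1/k}$. At $s=r/\kappa$,
\[
-\frac{f'(s)}s=mx_1,\qquad-f''(s)=\frac{k-1}{1-r^k}\,mx_1.
\]
Set $b=\hat z-\frac r\kappa e_1$, and denote by $\tilde h$ the component of $h$ orthogonal to $e_1$ and $\hat z$. Then
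\[
-D^2\Phi(z)[h,h]=m\left(|\tilde h|^2+\frac{k-1}{1-r^k}\langle h,b\rangle^2\right),
\]
and the identity extends to $r=0$ by continuity. This proves \eqref{eq_phi2}.
\end{proof}

\subsection{The vertical estimate}
We now replace the square root in \eqref{eq_cone} by a linear term.

\begin{proposition}\label{prop_main}
There is $C_0=C_0(n)$ with the following property. Assume that $E$ has slope at most $L_n$ in $\Om$, that $\partial E$ is minimal in $\Om$, and that $B(p_0,C_0R)\subseteq\Om$. If $p\in\overline E\cap B(p_0,R)$, $q\in B(p_0,R)\setminus E$ and $(z,t)=p^{-1}\cdot q$, then
\begin{equation}\label{eq_main}
x_1\leq\kappa|z_\perp|+\frac{C_0}{R}\,|t|.
\end{equation}
\end{proposition}
\begin{proof}
After a left translation and a dilation, we may assume that $p_0=0$ and $R=\frac12$. Taking $C_0$ large, we may also assume that $B_{1+3\Lambda}\subseteq\Om$, where $\Lambda$ is as in Proposition \ref{prop_cone}. Let $K\geq1$ be a large constant, depending only on $n$. Below, $C$ denotes positive constants which depend on $n$ but not on $K$. Set
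\[
A(p):=\frac{K}{1-\|p\|^4},\qquad p\in B_1.
\]
Since $\|p\|^4$ is a polynomial and $A\geq K$, for every unit vector $v$ we have
\begin{equation}\label{eq_A}
|Z_vA|\leq\frac{CA^2}K,\qquad|Z_v^2A|\leq\frac{CA^3}{K^2}.
\end{equation}
Consider the pairs $p\in\overline E\cap B_1$, $q\in\overline B_2\setminus E$ for which $(z,t)=p^{-1}\cdot q$ satisfies $z\in\C_\kappa$. We claim that, for all such pairs,
\begin{equation}\label{eq_claim}
\Gamma(p,q):=\Phi(z)-A(p)\,|t|\leq0.
\end{equation}
Since $A\leq2K$ on $B_{1/2}$, \eqref{eq_claim} and \eqref{eq_phibounds} imply \eqref{eq_main} when $z\in\C_\kappa$. When $z\notin\C_\kappa$, \eqref{eq_main} is trivial. Assume by contradiction that \eqref{eq_claim} fails.

\smallskip
\noindent\textbf{Step 1.} We show that $\Gamma$ has a positive local maximum. Let $(p,q)$ be a pair with $\Gamma(p,q)>0$. Then $A|t|<x_1$, where $A=A(p)$. Since $L|z_\perp|\leq x_1/2$, \eqref{eq_cone} gives $x_1^2\leq8L|t|$. Therefore
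\begin{equation}\label{eq_small}
t\neq0,\qquad A|t|\leq x_1,\qquad Ax_1\leq8L.
\end{equation}
In particular $\|p^{-1}\cdot q\|\leq C/A\leq C/K$, so that $q\in B_2$ if $K$ is large. Moreover, $\Gamma(p,q)\leq8L/A(p)$, which tends to $0$ as $p$ approaches $\partial B_1$. Hence $\Gamma$ attains its supremum at some pair, which we denote by $(p,q)$ from now on.

Since $\Phi(z)>0$ and $t\neq0$, $\Gamma$ is of class $C^2$ near $(p,q)$, and it has there a local maximum relative to $\overline E\times(\Om\setminus E)$. Set $\sigma=\sgn t$.

\smallskip
\noindent\textbf{Step 2.} We estimate the angle between the two normals. By \eqref{eq_move},
\[
N:=-\nabla_p\Gamma=D\Phi(z)-\sigma A\,Jz+|t|\,\nabla A,\qquad N':=\nabla_q\Gamma=D\Phi(z)+\sigma A\,Jz.
\]
By \eqref{eq_A} and \eqref{eq_small},
\begin{equation}\label{eq_err}
|t|\,|\nabla A|\leq\frac{CAx_1}K\leq\frac CK.
\end{equation}
Let $v\in\C_L$. By Proposition \ref{prop_cone}, $p\cdot sv\in\overline E$ and $q\cdot(-sv)\notin E$ for small $s>0$. By maximality, $\langle N,v\rangle\geq0$ and $\langle N',v\rangle\geq0$. Thus $N$, $N'$ and their sum belong to $\C_L^*$. Since $N+N'=2D\Phi(z)+|t|\nabla A$, it follows from \eqref{eq_dphi} and \eqref{eq_err} that
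\[
\ell\leq L+\frac CK\leq2L
\]
for $K$ large. Hence Proposition \ref{prop_phi} applies.

By homogeneity, $\langle N',z\rangle=\Phi(z)\geq x_1/2$ and $\langle N,z\rangle\geq x_1/2-Cx_1/K$. Therefore $N$ and $N'$ do not vanish. Set
\[
\nu:=\frac N{|N|},\qquad\nu':=\frac{N'}{|N'|},\qquad\delta:=|\nu-\nu'|.
\]
Since $\nu,\nu'\in\C_L^*$, we have $\delta<2$ and $\delta\leq2L\leq\kappa$. Furthermore, for $K$ large, \eqref{eq_phi1} and \eqref{eq_err} give $|N-N'|\leq3Ax_1$ and $|N+N'|\geq\frac32|D\Phi(z)|$. Consequently,
\[
\delta\leq\frac{2|N-N'|}{\max\{|N|,|N'|\}}\leq\frac{4|N-N'|}{|N+N'|}\leq\frac{8Ax_1}{|D\Phi(z)|}.
\]
By the last inequality in \eqref{eq_phi1}, $m\delta\leq24\kappa A$. Set $\mu:=\min\{1,A/m\}$, with $\mu=1$ if $m=0$. We have shown that
\begin{equation}\label{eq_delta}
\delta\leq24\kappa\mu,\qquad m\mu\leq A.
\end{equation}
Since $mx_1\leq2\kappa^2$ and $Ax_1\leq8L$, we also have
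\begin{equation}\label{eq_mu}
Ax_1\leq C\mu.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} We estimate the second derivatives. Let $(v_i)$ and $(v_i')$ be the frames given by Proposition \ref{prop_frames}, with $\theta=\mu/12$. By \eqref{eq_move},
\begin{equation}\label{eq_second}
\frac{d^2}{ds^2}\bigg|_{s=0}\Gamma(p\cdot sv_i,q\cdot sv_i')=D^2\Phi(z)[v_i'-v_i,v_i'-v_i]-2\sigma A\langle Jv_i,v_i'\rangle+\mathcal E_i,
\end{equation}
where
\[
\mathcal E_i=-|t|\,Z_{v_i}^2A+2\sigma\,(Z_{v_i}A)\,\langle Jz,v_i+v_i'\rangle.
\]
By \eqref{eq_A}, \eqref{eq_small}, \eqref{eq_phi1} and \eqref{eq_mu},
\begin{equation}\label{eq_t1}
\sum_i|\mathcal E_i|\leq\frac{CA^2x_1}{K}\leq\frac CK\,A\mu.
\end{equation}
By \eqref{eq_f1} and \eqref{eq_delta},
\begin{equation}\label{eq_t2}
-2\sigma A\sum_i\langle Jv_i,v_i'\rangle\geq3(n-1)A\theta-2A\delta\geq A\mu\left(\frac{n-1}{4}-48\kappa\right).
\end{equation}
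Finally, we combine \eqref{eq_phi2} with \eqref{eq_f2} and \eqref{eq_f3}, and we use $k\leq n$ and \eqref{eq_delta}. This gives
\begin{equation}\label{eq_t3}
\begin{split}
-\sum_iD^2\Phi(z)[v_i'-v_i,v_i'-v_i]&\leq m\Big(4(n-1)\theta^2+2\delta^2+8(k-1)(\theta^2+\delta^2)\Big)\\
&\leq m\Big(12(n-1)\theta^2+8k\delta^2\Big)\\
&\leq A\mu\left(\frac{n-1}{12}+4608\,k\kappa^2\right).
\end{split}
\end{equation}

\smallskip
\noindent\textbf{Step 4.} Sum \eqref{eq_second} over $i$, and apply Proposition \ref{prop_two}. Dividing by $A\mu>0$, we deduce from \eqref{eq_t1}, \eqref{eq_t2} and \eqref{eq_t3} that
\[
0\geq\frac{n-1}{6}-48\kappa-4608\,k\kappa^2-\frac CK\geq\frac{n-1}{12}-\frac CK,
\]
where the last inequality follows from \eqref{eq_param}. For $K$ large this is a contradiction, and \eqref{eq_claim} follows.
\end{proof}

\subsection{From the vertical estimate to smoothness}

\begin{proposition}\label{prop_smooth}
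Assume that $E$ has slope at most $L_n$ in $\Om$, and that $\partial E$ is minimal in $\Om$. Then, near each of its points, $\partial E$ is the intrinsic graph of a smooth function.
\end{proposition}
\begin{proof}
By a left translation, it suffices to argue near $0\in\partial E$.

\smallskip
\noindent\textbf{Step 1.} We write $\partial E$ as a Lipschitz graph along the orbits of \emph{left} translations. Every point can be written uniquely as $p=x_1e_1\cdot\pi(p)$, where
\[
\pi(z,t)=(z_\perp,\,t+x_1y_1)\in\WW.
\]
This change of coordinates preserves the Lebesgue measure. Let $p=se_1\cdot w\in\overline E$ and $q=s'e_1\cdot w'\notin E$ be close to $0$, with $w,w'\in\WW$. The first coordinate of $p^{-1}\cdot q$ is $s'-s$. Its last coordinate is that of $w^{-1}\cdot w'$, minus $(s'-s)(y_1+y_1')$. When $y_1$ and $y_1'$ are small, the latter term can be absorbed in \eqref{eq_main}, and we obtain
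\[
s'-s\leq C|w-w'|.
\]
Since $0\in\overline E\setminus E$, it follows that there is a Euclidean Lipschitz function $u$, with $u(0)=0$, such that
\[
E=\{G>0\}\quad\text{near }0,\qquad G:=x_1-u\circ\pi.
\]
We extend $u$ to a Lipschitz function on $\WW$. Let $U\subseteq\WW$ be a Euclidean ball centered at $0$. We choose it so small that the above description is valid near $\{G=0\}\cap\pi^{-1}(U)$, and that
\begin{equation}\label{eq_X1G}
X_1G=1-2y_1\,(\partial_tu)\circ\pi\geq\tfrac12\qquad\text{a.e. in }\pi^{-1}(U).
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We show that $\nu:=\nabla G/|\nabla G|$ satisfies
\begin{equation}\label{eq_weak}
\divv\nu=0\qquad\text{in the sense of distributions in }\pi^{-1}(U).
\end{equation}
We follow the scheme of \cite{JJ}, with a sup-convolution along left translations as in \cite{Wang}. In $\pi^{-1}(U)$, all level sets of $G$ are left translates of a piece of $\partial E$. If $G-\phi$ has a local maximum at $p$, then $-\phi$ has a local maximum at $p$ relative to $\{G\geq G(p)\}$. Hence $\M\phi(p)\geq0$, provided that $\nabla\phi(p)\neq0$.

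Fix an open set $O\Subset\pi^{-1}(U)$ and a small $\varrho>0$. For small $\lambda>0$, set
\[
G^\lambda(p):=\max_{|g|\leq\varrho}\left\{G(g\cdot p)-\frac{|g|^2}{2\lambda}\right\},\qquad p\in O.
\]
The functions $G^\lambda$ are uniformly locally Lipschitz, and they satisfy $X_1G^\lambda\geq\frac12$ by \eqref{eq_X1G}. Any maximizer $g_\lambda$ satisfies $|g_\lambda|\leq C\lambda$. Both functions
\begin{equation}\label{eq_touch}
p'\mapsto G(g_\lambda\cdot p)-\frac{|g_\lambda\cdot p\cdot(p')^{-1}|^2}{2\lambda},\qquad p'\mapsto G(g_\lambda\cdot p')-\frac{|g_\lambda|^2}{2\lambda}
\end{equation}
touch $G^\lambda$ from below at $p$. The first shows that $G^\lambda$ is semiconvex. The second shows that $\M G^\lambda\geq0$ wherever $G^\lambda$ has a second-order Taylor expansion, hence almost everywhere by Aleksandrov's theorem.

Consider the Euclidean mollifications of $G^\lambda$. Their first and second derivatives converge almost everywhere to those of $G^\lambda$. Locally, their Hessians are uniformly bounded from below, and their horizontal gradients are uniformly bounded away from zero. By \eqref{eq_M} and Fatou's lemma,
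\begin{equation}\label{eq_sub}
\int\left\langle\frac{\nabla G^\lambda}{|\nabla G^\lambda|},\nabla\psi\right\rangle\leq0\qquad\text{for every }\psi\in C^\infty_c(O),\ \psi\geq0.
\end{equation}
Let $\lambda\to0$ along a sequence, and let $p$ be a point where $G$ and all the functions $G^\lambda$ are differentiable. Write $G(g\cdot p)=G(p)+\langle\xi,g\rangle+o(|g|)$. Comparing $g_\lambda$ with the competitor $\lambda\xi$, we get $g_\lambda=\lambda\xi+o(\lambda)$. By the first function in \eqref{eq_touch}, the Euclidean gradient of $g\mapsto G^\lambda(g\cdot p)$ at $0$ is $g_\lambda/\lambda+O(\lambda)$, and it tends to $\xi$. Thus $DG^\lambda\to DG$ almost everywhere, and \eqref{eq_sub} gives $\divv\nu\geq0$. The same argument, applied to $-G$, proves \eqref{eq_weak}.

\smallskip
\noindent\textbf{Step 3.} We construct the approximating hypersurfaces. Let $\zeta(w)=\max\{r_0-|w|,0\}$, where $r_0\in(0,1)$ is smaller than the radius of $U$. Set
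\[
G_\pm:=G\pm\zeta\circ\pi,\qquad E_\pm:=\{G_\pm>0\}.
\]
Now let $O$ be a bounded open set containing the compact set $\pi^{-1}(\overline U)\cap\{|G|\leq1\}$. In particular, $E_+\setminus E_-\Subset O$. Denote by $P_\eps(F,O)$ the total variation of $(\nabla\chi_F,\eps T\chi_F)$ in $O$. Up to a constant factor, this is the perimeter of $g_\eps$. By compactness and lower semicontinuity, $P_\eps(\cdot,O)$ has minimizers among the sets $F$ with $E_-\subseteq F\subseteq E_+$. We choose a minimizer $F_\eps$ of largest volume in $O$, and we identify it with the set of its points of Lebesgue density one.

The functions $G_\pm$ are locally Lipschitz, and $G_\pm(se_1\cdot p)=G_\pm(p)+s$. Hence there is $\eta>0$, independent of $\eps$, such that $g\cdot E_\pm\subseteq E_\pm$ in $O$ and $g\cdot(E_+\setminus E_-)\Subset O$ whenever $g\in\hn$ satisfies
\begin{equation}\label{eq_g}
0\leq g_1\leq\eta,\qquad|g-g_1e_1|\leq\eta\,g_1.
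\end{equation}
Fix such a $g$, and set $F'=g\cdot F_\eps$. By left invariance, $F'$ minimizes $P_\eps(\cdot,O)$ among the sets lying between $g\cdot E_-$ and $g\cdot E_+$. In $O$, the set $F_\eps\cup F'$ lies between $E_-$ and $E_+$, while $F_\eps\cap F'$ lies between $g\cdot E_-$ and $g\cdot E_+$. Since
\[
P_\eps(F_\eps\cup F',O)+P_\eps(F_\eps\cap F',O)\leq P_\eps(F_\eps,O)+P_\eps(F',O),
\]
the union is again a minimizer. By the choice of $F_\eps$, we conclude that $g\cdot F_\eps\subseteq F_\eps$ in $O$.

Taking $g=se_1$, we see that, up to a null set, $F_\eps=\{x_1>u_\eps\circ\pi\}$ in $\pi^{-1}(U)$, where
\[
u_\eps(w):=\inf\{s\,:\,se_1\cdot w\in F_\eps\},\qquad|u_\eps-u|\leq\zeta.
\]
Next, let $M\geq1$, and let $w,w'\in U$ satisfy $M|w-w'|\leq\eta$. For $s$ in a bounded interval, the element $g$ which maps $se_1\cdot w$ to $(s+M|w-w'|)e_1\cdot w'$ satisfies
\[
g_1=M|w-w'|,\qquad|g-g_1e_1|\leq C|w-w'|,
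\]
with $C$ independent of $M$. If $M$ is large, \eqref{eq_g} holds. Therefore $u_\eps$ is $M$-Lipschitz on $U$, with $M$ independent of $\eps$.

\smallskip
\noindent\textbf{Step 4.} We show that $u_\eps\to u$ uniformly as $\eps\to0$. The argument is in the spirit of the uniqueness theorem of \cite{CHY}. For a Lipschitz function $h$ on $U$, set $V_h=\nabla(x_1-h\circ\pi)$. This vector depends only on $w=\pi(p)$, and it is affine in $Dh$. Comparing $F_\eps$ with $\{G>0\}$, we get
\begin{equation}\label{eq_energy}
\int_U|V_{u_\eps}|\,dw\leq\int_U\sqrt{|V_{u_\eps}|^2+\eps^2(\partial_tu_\eps)^2}\,dw\leq\int_U\sqrt{|V_u|^2+\eps^2(\partial_tu)^2}\,dw.
\end{equation}
Let $\bar u$ be the uniform limit of a sequence $u_{\eps_j}$, with $\eps_j\to0$. Then $u-\bar u$ is Lipschitz and compactly supported in $U$. By \eqref{eq_energy} and convexity, $\int_U|V_{\bar u}|\leq\int_U|V_u|$.

Set $f=(u-\bar u)\circ\pi$, and test \eqref{eq_weak} with $\chi(x_1)f$, where $\chi\in C_c^\infty(\rr)$ has integral one. The term containing $\chi'$ vanishes upon integration in $x_1$. We are left with $\int_U\langle\nu,V_{\bar u}-V_u\rangle=0$. Hence
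\[
\int_U|V_{\bar u}|\leq\int_U|V_u|=\int_U\langle\nu,V_{\bar u}\rangle.
\]
It follows that $\nabla f=V_{\bar u}-V_u$ is parallel to $\nabla G$ almost everywhere.

Let $\vartheta=dt+\langle Jz,dz\rangle$ be the contact form. The $2$-form $\beta=df\wedge dG$ has locally bounded coefficients, and it is closed in the sense of distributions. By the above, it vanishes on pairs of horizontal vectors, so that $\beta=\vartheta\wedge\gamma$ for a $1$-form $\gamma$. Differentiating the identity $\vartheta\wedge\beta=0$, we get $d\vartheta\wedge\vartheta\wedge\gamma=0$. Thus $d\vartheta\wedge\gamma$ vanishes on the horizontal distribution. There $d\vartheta$ is a symplectic form in dimension $2n\geq4$, and the wedge product with it is injective on $1$-forms. Therefore $\gamma$ vanishes on horizontal vectors, and $\beta=0$.

Finally, we contract $df\wedge dG=0$ with the generator of the translations $p\mapsto se_1\cdot p$. Along this vector field, $f$ is constant and $G$ has derivative one. We obtain $df=0$, whence $\bar u=u$.

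\smallskip
\noindent\textbf{Step 5.} By Step 4, $|u_\eps-u|\leq\zeta/2$ on $\{|w|<r_0/2\}$ for $\eps$ small. On this ball the obstacles are not active, so $u_\eps$ is a Lipschitz critical point of the functional in the middle of \eqref{eq_energy}. For fixed $\eps$, its integrand is smooth, with positive definite Hessian in the gradient variable. By the De Giorgi--Nash and Schauder theorems, $u_\eps$ is smooth there, and the zero set of $G_\eps:=x_1-u_\eps\circ\pi$ has zero mean curvature with respect to $g_\eps$.

Near $0$, the functions $G_\eps$ are uniformly Lipschitz and converge uniformly to $G$. Moreover, $X_1G_\eps\geq1-2M|y_1|\geq\frac12$ in a neighborhood of $0$ which does not depend on $\eps$. By the implicit function theorem, near $0$ the zero sets of $G_\eps$ are the intrinsic graphs of smooth functions $\varphi_\eps$, defined on a fixed neighborhood of $0$ in $\WW$. These functions are bounded in the Euclidean Lipschitz norm, and they converge uniformly to a function whose intrinsic graph is $\partial E$ near $0$. Theorem \ref{thm_ccm} concludes the proof.
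\end{proof}

\subsection{Proof of Theorem \ref{thm_regularity}}
By Section \ref{sec_slope}, $E_\varphi$ has slope at most $L_n$ in $\Om=U\cdot\rr e_1$. Hence $\varphi\in C^\infty(U)$ by Proposition \ref{prop_smooth}. Let $p$ and $q$ be the points of the graph over $w$ and $w\cdot(0,\tau)$, respectively. Then
\[
p^{-1}\cdot q=\Big(\big(\varphi(w\cdot(0,\tau))-\varphi(w)\big)e_1,\ \tau\Big).
\]
For small $\tau$, we apply Proposition \ref{prop_main}, with $p_0=p$ and with radius $R/C_0$, to the pairs $(p,q)$ and $(q,p)$. This gives $|\varphi(w\cdot(0,\tau))-\varphi(w)|\leq C_0^2|\tau|/R$, and \eqref{eq_dt} follows.\qed

\subsection{Proof of Theorem \ref{thm_bernstein} and Corollary \ref{cor_gauss}}
Assume that $E$ has slope at most $L_n$ in $\hn$, and that $\partial E$ is non-empty and minimal. Letting $R\to\infty$ in \eqref{eq_main}, we get
\begin{equation}\label{eq_global}
x_1(q)-x_1(p)\leq\kappa\,|z_\perp(q)-z_\perp(p)|\qquad\text{for every }p\in\overline E,\ q\notin E.
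\end{equation}
Define
\[
\psi(z_\perp):=\inf\big\{x_1(p)+\kappa|z_\perp-z_\perp(p)|\,:\,p\in\overline E\big\},\qquad z_\perp\in\rr^{2n-1}.
\]
By \eqref{eq_global}, $\psi$ is finite and $\kappa$-Lipschitz, and $\{x_1>\psi(z_\perp)\}\subseteq E$. The opposite inclusion holds because $E$ is open. By Proposition \ref{prop_smooth}, $\partial E$ is smooth, and hence so is $\psi$.

Testing Definition \ref{def_min} with $\pm(x_1-\psi)$, we get $\M(x_1-\psi)=0$. Since $\psi$ does not depend on $t$, this is the Euclidean minimal surface equation on $\rr^{2n-1}$. By Moser's theorem \cite{Moser}, its entire solutions with bounded gradient are affine. Therefore $E$ is a vertical half-space. Choosing $E=E_\varphi$ proves Theorem \ref{thm_bernstein}.

In Corollary \ref{cor_gauss}, we may assume, after a unitary transformation, that the cap is centered at $e_1$. Then $\nu_E\in\C_{L_n}^*$ almost everywhere, so that $E$ has slope at most $L_n$. By Proposition \ref{prop_minimizer}, $\partial E$ is minimal. The two conclusions follow from Proposition \ref{prop_smooth} and from the argument above.\qed

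\end{document}
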